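\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{pr}{Proposition}
\newtheorem{co}{Corollary}
\newtheorem{re}{Remark}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\e{\varepsilon}
\def\pf{\noindent{\bf Proof: \ }}
\def\endpf{\hfill\vrule height6pt width6pt depth0pt\medskip}

\title{Optimal Dimension Reduction in General Banach Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For large $D$, any $k$ points in an infinite dimensional Banach space $X$ embed with distortion $D$ into a subspace of $X$ of dimension at most $e^{-cD}k+C\log k$, and the exponential rate is best possible. In fact, there is a single space of cotype 2 in which no bounded distortion reduces the dimension to $o(k)$. There is also a uniformly convex space in which no bounded distortion reduces it to $O(k^{1-\e})$.
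\end{abstract}

\section{Introduction}
Johnson and Lindenstrauss \cite{jl} proved that $k$ points in a Hilbert space can be placed, with small distortion, in a subspace of dimension $O(\log k)$. They asked (Problem 3 there) what remains of this in other Banach spaces. For an infinite dimensional Banach space $X$, let $n_X(k,D)$ be the least $n$ such that every set of at most $k$ points of $X$ embeds with distortion at most $D$ into an $n$-dimensional linear subspace of $X$. The embedding need not be linear. Trivially $n_X(k,1)\le k-1$. At the other end, Bourgain's embedding theorem \cite{bo1}, combined with \cite{jl} and \cite{dv}, gives dimension $O(\log k)$ with distortion $O(\log k)$.

For $1\le p<2$, Newman and Rabinovich \cite{nr} ($p=1$) and Schechtman \cite{sc2} showed that $k$ points in $L_p$ embed with distortion $1+\e$ even into $\ell_p^n$ with $n$ linear in $k$. Whether bounded distortion allows a sublinear dimension is asked in Naor's survey \cite{n}. For $L_p$, $1<p<\infty$, this was recently settled in \cite{oa}: $n_{L_p}(k,D)=k^{o(1)}$ for every $D>1$. Polynomial lower bounds are known for $\ell_\infty$ ($k^{c/D}$, \cite{m}), and for $L_1$ and the trace class ($k^{c/D^2}$, \cite{bc}, \cite{nps}). In all of them the exponent tends to zero as $D$ grows.

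Here we determine the worst case over all spaces. For $C\le D\le\log k$,
\[
\sup_X n_X(k,D)=e^{-\Theta(D)}k .
\]
Moreover, one space $X$ of cotype 2 satisfies $\limsup_k n_X(k,D)/k\ge e^{-CD}$ for every $D$. So in general the trivial bound has the right order in $k$, and the sublinear dimension question has a negative answer. In Section 3 we construct a uniformly convex space in which, for every $D$, the dimension must be $k^{1-o(1)}$ along a sequence of $k$'s. Thus the theorem of \cite{oa} does not extend to uniformly convex spaces. Our examples are not classical spaces, and we do not determine the order of $n_{L_p}(k,D)$.

Throughout, $c$ and $C$ are positive absolute constants which may change from line to line.

\section{The main result}

Our tools are classical. The first combines the Johnson--Lindenstrauss Lemma with Dvoretzky's theorem. The second is the expansion of random cubic graphs.

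\begin{thm}{(\cite{jl}, \cite{dv})}\label{thm:jl}
Any $k\ge2$ points in a Hilbert space embed with distortion $4$ into a subspace of dimension at most $C\log k$ of any infinite dimensional Banach space.
\end{thm}

\begin{thm}{(\cite{bol})}\label{thm:exp}
With probability tending to $1$ as the even integer $k$ grows, a uniformly random $3$-regular graph on $k$ vertices has at least $c|S|$ edges leaving every set $S$ of at most $k/2$ vertices.
\end{thm}

Put $W=\ell_1(\ell_2(\ell_1))$. This is a 2-concave lattice, so it has cotype 2. In a graph, $d$ denotes the path metric, and $\E_v$, $\E_{uv}$ denote averages over the vertices and over the edges. We write $\bar g=\E_v g(v)$.

\begin{co}\label{co:graph}
For every large even $k$ there is a $3$-regular graph $G$, on a set $V$ of $k$ vertices, such that:
\begin{itemize}
\item[(a)] For all $\rho\ge1$, every $S\subset V$ with $|S|\le e^{-20\rho}k$ spans at most $(1+1/\rho)|S|$ edges.
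\item[(b)] Every $g:V\to W$ satisfies $\E_v\|g(v)-\bar g\|\le C\,\E_{uv}\|g(u)-g(v)\|$.
\end{itemize}
\end{co}

\pf By the configuration model, any given $m\le k$ edges are all present in the random graph with probability at most $C(9/k)^m$. For $1\le s\le e^{-20}k$ put $j=\lfloor 20s/\log(k/s)\rfloor+1$ and $m=s+j\le 3s$. The probability that some $s$ vertices span at least $m$ edges is at most
\[
C\Big(\frac{ek}{s}\Big)^s\Big(\frac{es}{2}\Big)^m\Big(\frac9k\Big)^m
\le Ce^{9s}\Big(\frac sk\Big)^j\le Ce^{-s}\Big(\frac sk\Big)^{1/2}.
\]
The sum over $s$ tends to zero. So some graph satisfies both (a) and the conclusion of Theorem \ref{thm:exp}.

Expansion gives the inequality in (b) for indicator functions, with an absolute constant $\gamma$. Integrating over level sets gives it for real $g$. It then holds for $L_1$-valued $g$, and in particular for $\ell_1$-valued and $\ell_2$-valued $g$. Now let $g=(g_i)$ take values in $\ell_2(\ell_1)$, and put
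\[
\phi(v)=(\|g_i(v)-\bar g_i\|_1)_i\in\ell_2,\qquad \Delta=\E_{uv}\|g(u)-g(v)\|.
\]
Since $\|\phi(u)-\phi(v)\|_2\le\|g(u)-g(v)\|$, we have $\E_v\|\phi(v)-\bar\phi\|_2\le\gamma\Delta$. Also $\bar\phi_i\le\gamma\E_{uv}\|g_i(u)-g_i(v)\|_1$, so $\|\bar\phi\|_2\le\gamma\Delta$. Hence $\E_v\|\phi(v)\|_2\le2\gamma\Delta$. Summing over the outer coordinates of $W$ gives (b).
\endpf

Small subsets of a random graph are known to be much closer to $L_1$ than the whole graph; see \cite{al} and \cite{cmm}. We shall transfer this phenomenon from small subsets to all linear subspaces of small dimension. The next lemma is a variant of the decompositions in those papers. For a forest $T$, $d_T$ is its path metric, which is infinite between different components.

\begin{lm}\label{lm:forest}
Let $1\le r\le\rho$ be integers. Let $H$ be a finite graph in which every vertex set $S$ spans at most $(1+1/\rho)|S|$ edges. Then there is a random spanning forest $T$ of $H$, whose components are rooted trees of depth less than $r$, such that $\E\min\{d_T(u,v),r\}\le5$ for every edge $uv$ of $H$.
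\end{lm}

\pf Apply Hall's theorem to $\rho$ copies of each edge and $\rho+1$ copies of each vertex. It follows that each edge can distribute mass $\rho/(\rho+1)$ between its endpoints so that no vertex receives more than $1$. A doubly substochastic matrix is an average of partial permutation matrices. So there is a random set of edges, containing each edge with probability $\rho/(\rho+1)$, whose members can be assigned to distinct endpoints.

In the subgraph formed by these selected edges, no component has more edges than vertices, so each component has at most one cycle. Delete a uniformly random edge from each cycle to get a forest $T'$. Given that $uv$ was selected, $d_{T'}(u,v)$ has expectation at most $2$.

Root each tree of $T'$ and choose a uniformly random residue modulo $r$. Let $T$ be obtained by deleting the edges between depths $j$ and $j+1$, for all $j$ with that residue. Each edge of $T'$ is deleted with probability $1/r$. Thus, given $T'$, the expectation of $\min\{d_T(u,v),r\}$ is at most $2d_{T'}(u,v)$. The full expectation is at most $4+r/(\rho+1)\le5$.
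\endpf

For $L\ge1$ and a finite sequence $x$ let
\[
\|x\|_{(L)}=\max\{\langle f,x\rangle:\ \|f\|_\infty\le1,\ \|f\|_2\le L\}.
\]
This is a lattice norm and $\|x\|_{(L)}\ge\|x\|_2$. Part (a) below is a standard Rosenthal type estimate (cf.\ \cite{js}).

\begin{lm}\label{lm:K}
(a) Let $\xi_i$ be independent $\{0,1\}$-valued variables with mean $L^{-2}$. Then
\[
2^{-1/2}\|x\|_{(L)}\le L^2\,\E\Big(\sum_i\xi_ix_i^2\Big)^{1/2}\le\|x\|_{(L)} .
\]
(b) If $|x_i|\le L^{-2}\|x\|_2$ for all $i\notin A$, then $L\|x1_{A^c}\|_2\le\|x\|_{(L)}$.
\end{lm}

\pf (a) The middle expression is a norm dominated by both $\|x\|_1$ and $L\|x\|_2$. So its norming functionals satisfy $\|f\|_\infty\le1$ and $\|f\|_2\le L$, which gives the upper bound. Conversely, let $f$ satisfy these two constraints and $f_ix_i\ge0$. Given $\xi_i=1$, the expectation of $\sum_j\xi_jf_j^2$ is at most $2$. By the Cauchy--Schwarz and Jensen inequalities (with $0/0=0$),
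\[
\E\Big(\sum_i\xi_ix_i^2\Big)^{1/2}\ge\sum_i\E\frac{\xi_if_ix_i}{(\sum_j\xi_jf_j^2)^{1/2}}\ge\frac{\langle f,x\rangle}{\sqrt2L^2}.
\]
(b) Put $y=x1_{A^c}$. The claim is clear if $L\|y\|_2\le\|x\|_2$. Otherwise $f=Ly/\|y\|_2$ satisfies the two constraints and $\langle f,x\rangle=L\|y\|_2$.
\endpf

We now define our building block. Let $G$ be as in Corollary \ref{co:graph} and let $\rho=2^m$. For $i=0,\dots,m$ put $K_i=4^{3\rho-2^{i+1}}$, and let $B_i$ be the set of $f\in\R^V$ such that
\[
\|f\|_\infty\le1,\qquad \|f\|_2\le K_i,\qquad |f(u)-f(v)|\le2^{-i}\ \text{ for all edges } uv .
\]
Let $X(G,\rho)$ be $\R^V$ with the norm
\[
\|x\|=\sum_{i=0}^m4^iN_i(x),\qquad N_i(x)=\max_{f\in B_i}\langle f,x\rangle .
\]
Write $K=K_0\le4^{3\rho}$. Note that $K_m=4^\rho$, $K_{i-1}=4^{2^i}K_i$ and $\sum_i4^iK_i\le2K$. Hence
\begin{equation}\label{eq:basic}
N_0(x)\le\|x\|_{(K)}\le2N_0(x)\le 2\|x\|,\qquad \|x\|\le2K\|x\|_2 .
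\end{equation}
We shall use repeatedly that a ball of integer radius $r$ in $G$ has at most $4^r$ vertices.

\begin{pr}\label{pr:block}
Assume $k\ge e^{40\rho}$. Then in $X(G,\rho)$:
\begin{itemize}
\item[(a)] The points $z_v=e_v/\rho$, $v\in V$, satisfy
\[
\min\{d(u,v),\rho\}\le\|z_u-z_v\|\le3\min\{d(u,v),\rho\}.
\]
\item[(b)] Every subspace of dimension at most $e^{-40\rho}k$ is $C$-isomorphic to a subspace of $W$.
\item[(c)] The cotype $2$ constant is at most $C$.
\end{itemize}
\end{pr}

\pf (a) The upper bound follows from $N_i(e_u-e_v)\le\min\{2^{-i}d(u,v),2\}$. For the lower bound use the function $(1-d(\cdot,u)/\rho)_+$, which belongs to $B_m$.

\medskip
(b) We first prove:
\begin{equation}\label{eq:coord}
\text{if } |A|\le4^{-\rho}e^{-20\rho}k, \text{ then } \R^A \text{ is $C$-isomorphic to a subspace of } W.
\end{equation}
The idea is to place a norm induced from $W$ between $N_i$ and $11N_{i-1}$. The geometric weights then absorb the shift in $i$.

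Let $H$ be the subgraph induced on $\{v:d(v,A)\le\rho\}$. By Corollary \ref{co:graph}(a), Lemma \ref{lm:forest} applies to $H$. Fix $1\le i\le m$, and let $T$ be the resulting random forest for $r=2^i$. For a component $P$ of $T$ with root $o$, and an edge $e$ of $P$, let $P_e$ be the set of vertices which $e$ separates from $o$. For $x\in\R^A$ put
\[
\|x\|_P=\Big|\sum_{v\in P}x(v)\Big|+\frac1r\sum_{e}\Big|\sum_{v\in P_e}x(v)\Big| .
\]
By summation by parts, this is the maximum of $\langle g,x\rangle$ over all $g$ supported on $P$ which have $|g(o)|\le1$ and increments at most $1/r$ along the edges of the tree $P$. Call such $g$ admissible for $P$. They satisfy $\|g\|_\infty\le2$ and $\|g\|_2\le2^{r+1}$. Put $L=2rK_i$ and
\[
\tilde N_i(x)=\E\,\big\|(\|x\|_P)_P\big\|_{(L)} .
\]
Each $\|x\|_P$ is the $\ell_1$ norm of a linear image of $x$. So, by Lemma \ref{lm:K}(a), $\tilde N_i(x)$ is $\sqrt2$-equivalent to the norm of a linear image of $x$ in $W$. We claim that
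\begin{equation}\label{eq:sandwich}
N_i(x)\le\tilde N_i(x)\le11N_{i-1}(x),\qquad x\in\R^A .
\end{equation}

Let $f\in B_i$ and put $c_P=\min\{1,2r\max_P|f|\}$. Then $f1_P$ is $c_P$ times an admissible function, and $(\sum_Pc_P^2)^{1/2}\le L$. So, for every $T$,
\[
\langle f,x\rangle\le\sum_Pc_P\|x\|_P\le\|(\|x\|_P)_P\|_{(L)} .
\]
This proves the first inequality in (\ref{eq:sandwich}).

For the second, write $\tilde N_i(x)=\langle h,x\rangle$, where $h=\E h_T$ and $h_T=\sum_Pc_Pg_P$, with $g_P$ admissible, $0\le c_P\le1$ and $(\sum_Pc_P^2)^{1/2}\le L$. Then
\[
\|h_T\|_\infty\le2,\qquad \|h_T\|_2\le2^{r+1}L\le4K_{i-1},
\]
and $|h_T(u)-h_T(v)|\le\frac4r\min\{d_T(u,v),r\}$ for $u,v$ in $H$. By Lemma \ref{lm:forest}, the increments of $h$ along the edges of $H$ are at most $20/r$. Let $\chi=(1-d(\cdot,A)/\rho)_+$. It equals $1$ on $A$, and it vanishes at both ends of every edge which is not in $H$. Hence the increments of $\chi h$ along all edges of $G$ are at most $20/r+2/\rho\le22/r$. Thus $\chi h/11\in B_{i-1}$. Since $\langle\chi h,x\rangle=\langle h,x\rangle$, (\ref{eq:sandwich}) follows.

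Multiplying (\ref{eq:sandwich}) by $4^i$, summing, and using (\ref{eq:basic}), we get
\[
\|x\|\le\|x\|_{(K)}+\sum_{i=1}^m4^i\tilde N_i(x)\le46\|x\|,\qquad x\in\R^A .
\]
Lemma \ref{lm:K}(a) applies also to the term $\|x\|_{(K)}$, so (\ref{eq:coord}) is proved.

Now let $Y$ be any subspace of dimension $n\le e^{-40\rho}k$, and let $y_1,\dots,y_n$ be a basis of $Y$ which is orthonormal in $\ell_2(V)$. Put
\[
A=\Big\{v:\ \sum_jy_j(v)^2>K^{-4}\Big\}.
\]
Then $|A|\le nK^4\le4^{-\rho}e^{-20\rho}k$. Every $x\in Y$ satisfies $|x(v)|\le K^{-2}\|x\|_2$ for $v\notin A$. By Lemma \ref{lm:K}(b) and (\ref{eq:basic}),
\[
\|x1_{A^c}\|\le2K\|x1_{A^c}\|_2\le4\|x\|,
\]
and therefore
\[
\|x\|\le\|x1_A\|+2K\|x1_{A^c}\|_2\le9\|x\|,\qquad x\in Y.
\]
Together with (\ref{eq:coord}), this proves (b).

\medskip
(c) Let $x=\sum_j\e_jx_j$, where the $\e_j$ are independent random signs. Put
\[
\sigma(v)=\Big(\sum_jx_j(v)^2\Big)^{1/2},\qquad A=\{v:\ \sigma(v)>K^{-2}\|\sigma\|_2\}.
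\]
Then $|A|\le K^4$, so (\ref{eq:coord}) applies. By (\ref{eq:basic}), convexity, Khintchine's inequality and Lemma \ref{lm:K}(b),
\[
\E\|x\|\ge\tfrac12\big\|\E|x|\big\|_{(K)}\ge\tfrac13\|\sigma\|_{(K)}\ge\tfrac13K\|\sigma1_{A^c}\|_2 .
\]
Hence both $(\sum_j\|x_j1_{A^c}\|^2)^{1/2}$ and $\E\|x1_{A^c}\|$ are at most $2K\|\sigma1_{A^c}\|_2\le6\E\|x\|$. Since $W$ has cotype 2, (\ref{eq:coord}) gives
\[
\Big(\sum_j\|x_j1_A\|^2\Big)^{1/2}\le C\E\|x1_A\|\le7C\E\|x\| .
\]
The estimates on $A$ and on $A^c$ together prove (c).
\endpf

We can now determine how far the dimension can be reduced in an arbitrary space.

\begin{thm}\label{thm:main}
There are absolute constants $c,C>0$ such that:
\begin{itemize}
\item[(i)] For every infinite dimensional Banach space $X$, all $k\ge2$ and all $D\ge C$,
\[
n_X(k,D)\le e^{-cD}k+C\log k .
\]
\item[(ii)] For all $k\ge2$ and $D\ge1$ there is a space $X$, $e^{CD}$-isomorphic to $\ell_2$, with
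\[
n_X(k,D)\ge e^{-CD}k .
\]
\item[(iii)] There is a Banach space $X$ of cotype $2$ such that, for every $D\ge1$, the inequality $n_X(k,D)\ge e^{-CD}k$ holds for infinitely many $k$.
\end{itemize}
\end{thm}

\pf We begin with (iii). Let $\rho_1,\rho_2,\dots$ be powers of $2$, with each power occurring infinitely often. Put $k_0=1$ and choose inductively large even integers $k_j$ so that, with $d_j=k_1+\dots+k_{j-1}$,
\begin{equation}\label{eq:lac}
k_j\ge e^{40\rho_j}k_{j-1},\qquad k_j>2\cdot4^{\rho_j}(13\rho_j)^{d_j}.
\end{equation}
Let $G_j$ be the graph of Corollary \ref{co:graph} on $k_j$ vertices. Let $X$ be the $\ell_1$-sum of the spaces $X_j=X(G_j,\rho_j)$. By Proposition \ref{pr:block}(c) and Minkowski's inequality, $X$ has cotype 2.

By Proposition \ref{pr:block}(b), there is an absolute constant $\Gamma$ with which the inequality of Corollary \ref{co:graph}(b) holds for maps from any $G_j$ into any subspace of any $X_i$ of dimension at most $e^{-40\rho_i}k_i$. Given $D$, let $\rho$ be the least power of $2$ larger than $(12\Gamma+1)D$, and take any $j$ with $\rho_j=\rho$. Suppose that the $k_j$ points $z_v\in X_j$ embed with distortion $D$ into a subspace $Y\subset X$ with $\dim Y\le e^{-40\rho}k_j$. After scaling, we get a map $g:G_j\to Y$ with
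\[
\min\{d(u,v),\rho\}\le\|g(u)-g(v)\|\le3D\min\{d(u,v),\rho\}.
\]
Write $g=g'+g''$, where $g'$ is the component in $X_1\oplus\dots\oplus X_{j-1}$.

By (\ref{eq:lac}), for each $i\ge j$ the projection of $Y$ to $X_i$ has dimension at most $e^{-40\rho_i}k_i$. Summing over these $i$ we get $\E_v\|g''(v)-\bar g''\|\le3\Gamma D$. So at least $k_j/2$ vertices, which we call good, satisfy $\|g''(v)-\bar g''\|\le6\Gamma D$.

The image of $g'$ lies in a ball of radius $3D\rho$ in a space of dimension $d_j$. It can therefore be covered by $(13\rho)^{d_j}$ sets of diameter at most $D$. By (\ref{eq:lac}), more than $4^\rho$ good vertices are mapped into one of these sets. Two of them, $u$ and $v$, must have $d(u,v)>\rho$. Then
\[
\rho\le\|g(u)-g(v)\|\le D+12\Gamma D,
\]
a contradiction. Thus $n_X(k_j,D)>e^{-40\rho}k_j\ge e^{-CD}k_j$.

\medskip
For (ii), take the same $\rho$, and let $k'$ be the even one of $k-1$ and $k$. By enlarging $C$ we may assume that $k'\ge e^{40\rho}$ and that Corollary \ref{co:graph} applies to $k'$, since otherwise $e^{-CD}k\le1$. Let $X=X(G,\rho)\oplus_1\ell_2$, where $G$ has $k'$ vertices. By (\ref{eq:basic}), $X$ is $e^{CD}$-isomorphic to $\ell_2$. The argument above, with $g'=0$, gives $n_X(k,D)>e^{-40\rho}k'$.

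\medskip
We turn to (i). Let $M\subset X$ have at most $k$ points; adding points, we may assume $|M|=k$. Let $1\le J\le\log_2k$ be an integer. It suffices to embed $M$ with distortion $CJ$ into a subspace of dimension at most $2^{-J}k+C\log k$, and then take the largest $J\le\log_2k$ with $CJ\le D$.

Balls are now taken in $M$. Let $r_j(x)$ be the least radius for which the closed ball around $x$ has at least $2^j$ points, and put $r=r_J$. The function $r$ is positive and 1-Lipschitz. Go over the points in increasing order of $r$, keeping a point $x$ if its ball $B(x,r(x))$ is disjoint from the balls of the points already kept. This gives a set $S$ with $|S|\le2^{-J}k$ and a map $s:M\to S$ with $\|s(z)-z\|\le2r(z)$.

We smooth $s$ by a partition of unity of the kind used in \cite{jls}. Put $q=J+1$ and
\[
u_x(z)=\Big(1-\frac{\|x-z\|}{r(x)}\Big)_+,\qquad
p_x=\frac{u_x^q}{\|u_x\|_q^q},\qquad
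F(x)=\sum_{z\in M}p_x(z)s(z).
\]
If $p_x(z)>0$, then $r(z)\le2r(x)$, so $\|s(z)-x\|\le5r(x)$. In particular,
\begin{equation}\label{eq:close}
\|F(x)-x\|\le5r(x).
\end{equation}

Fix $x,y\in M$ with $r(x)\le r(y)$, and put $\delta=\|x-y\|$. We claim that $\|F(x)-F(y)\|\le88q\delta$. If $\delta\ge r(x)$, then $r(y)\le2\delta$ and this follows from (\ref{eq:close}). So assume $\delta<r(x)$. Since $r$ is 1-Lipschitz, $\|u_x-u_y\|_\infty\le2\delta/r(x)$. This difference is supported on fewer than $2^q$ points, so $\|u_x-u_y\|_q\le4\delta/r(x)$. Both vectors have $\ell_q$ norm at least $1$, so normalizing them at most doubles their distance. By H\"older's inequality, $u\mapsto u^q$ is $q$-Lipschitz from the positive part of the unit ball of $\ell_q$ to $\ell_1$. Hence
\[
\|p_x-p_y\|_1\le8q\delta/r(x).
\]
All the points $s(z)$ occurring in $F(x)$ or $F(y)$ are within $11r(x)$ of $x$, and the claim follows.

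By (\ref{eq:close}), $\|F(x)-F(y)\|\ge\delta/2$ when $r(y)\le\delta/20$. For the remaining pairs we use the first $J$ densities of Bourgain's embedding \cite{bo1}. Choose $j$ uniformly from $\{1,\dots,J\}$, and let $A\subset M$ contain each point independently with probability $2^{-j}$. Let $\psi(x)$ be the random variable ${\rm dist}(x,A)$, taken to be $0$ if $A$ is empty. Then $\psi$ is 1-Lipschitz into $L_2$.

Put $t_j=\min\{\delta/4,\max\{r_j(x),r_j(y)\}\}$, so that $t_0=0$. If $t_j>t_{j-1}$, then the open ball of radius $t_j$ around one of $x,y$ has fewer than $2^j$ points. The closed ball of radius $t_{j-1}$ around the other has at least $2^{j-1}$ points. These balls are disjoint, so given $j$, the set $A$ misses the first and meets the second with probability at least $1/12$. It follows that
\[
\|\psi(x)-\psi(y)\|_{L_2}\ge\frac1{12J}\sum_{j=1}^J(t_j-t_{j-1})=\frac{\min\{\delta/4,r(y)\}}{12J}.
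\]
Therefore $x\mapsto(F(x),J\psi(x))$ has distortion at most $CJ$ as a map into $E\oplus_1L_2$, where $E={\rm span}\,S$.

Finally, take finitely many norm one functionals which 2-norm $E$, and let $X_0$ be their common kernel. Then $\|e\|+\|w\|\le5\|e+w\|$ for $e\in E$ and $w\in X_0$. By Theorem \ref{thm:jl}, $\psi(M)$ embeds with distortion $4$ into a subspace $E'\subset X_0$ of dimension at most $C\log k$. The subspace $E+E'$ is the required one.
\endpf

\begin{re}{\rm
Condition (\ref{eq:lac}) allows us to include in $X$ infinitely many summands with $\rho_j\to\infty$ and $k_j$ of order $e^{80\rho_j}$. For these, $G_j$ has diameter $O(\rho_j)$. So, by Proposition \ref{pr:block}(a), the cotype 2 space $X$ contains a sequence of cubic expanders with bounded distortion. By \cite{llr}, the Euclidean distortion of these $k$-point subsets of $X$ is of order $\log k$.}
\end{re}

\section{Uniformly convex spaces}

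For uniformly convex spaces we use a different obstruction, and obtain a bound which is only nearly linear. We take many small spaces, none of which embeds well in the sum of the others. The construction uses random spaces in the spirit of Gluskin \cite{g}, the empirical method of \cite{sc1}, and a smoothing argument like that in Bourgain's discretization theorem \cite{bo2}.

\begin{thm}\label{thm:uc}
There is a uniformly convex Banach space $X$ such that, for every $D\ge1$,
\[
\limsup_{k\to\infty}\frac{\log n_X(k,D)}{\log k}=1 .
\]
\end{thm}

\pf Let $R$ be a large integer, $M=R^8$ and $0<\theta\le1/2$. Below, $\e$ is uniformly distributed on $\{-1,1\}^R$. Given $a=(a_1,\dots,a_M)$ with $a_t\in\{-1,1\}^R$, let $Z_a$ be ${\mathbb C}^R$ with unit ball the absolutely convex hull of the $e_j$ and the $a_t$. Let $E_a$ be the complex interpolation space $[\ell_2^R,Z_a]_\theta$, viewed as a real space. In $E_a$,
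\begin{equation}\label{eq:Ea}
\|e_j\|\le1,\qquad \|a_t\|\le R^{(1-\theta)/2},\qquad \E\|\e\|\ge\tfrac1{10}\sqrt{R/\log R}.
\end{equation}
For the last estimate, note that with probability at least $1/2$ we have $\max_t|\langle\e,a_t\rangle|\le5\sqrt{R\log R}$. The functional $\langle\e,\cdot\rangle$ then has norm at most $5\sqrt{R\log R}$ on both endpoint spaces, and hence on $E_a$.

Interpolating the map $(x,y)\mapsto(x+y,x-y)$ gives, with $q=2/(1-\theta)\le4$,
\begin{align}
\|x+y\|^q+\|x-y\|^q&\le2^{q-1}(\|x\|^q+\|y\|^q),\label{eq:cl}\\
\|x+y\|^2+\|x-y\|^2&\le2^{1+\theta}(\|x\|^2+\|y\|^2).\label{eq:jvn}
\end{align}

Say that $a$ samples a normed space $Z$ if every linear $T:\R^R\to Z$ satisfies
\[
\E\|T\e\|^2\le\frac4M\sum_{t=1}^M\|Ta_t\|^2 .
\]
If $\dim Z\le2R$, a uniformly random $a$ samples $Z$ with probability at least $1-e^{-R^4/100}$. Indeed, if $\E\|T\e\|^2=1$, then $\|Te_j\|\le1$, so $\|T\e\|^2\le R^2$. By Hoeffding's inequality, $(M^{-1}\sum_t\|Ta_t\|^2)^{1/2}$ lies in $[0.9,1.1]$ except with probability $2e^{-R^4/50}$. It suffices to have this on a $0.1$-net of the unit sphere of the norm $(\E\|T\e\|^2)^{1/2}$, and there is such a net with at most $21^{2R^2}$ points.

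Put $N=\lceil e^{R^3}\rceil$. Choosing independently, we find $a^1,\dots,a^N$ such that each $a^i$ samples $\ell_2^R$ and all the $E_{a^j}$ with $j\ne i$. Call $E_{a^1},\dots,E_{a^N}$ the family with parameters $(R,\theta)$.

Put $R_0=2$ and choose parameters $(R_l,\theta_l)$ inductively, with $R_l$ increasing. First take $\theta_l$ so small that (\ref{eq:jvn}) forces every subspace of dimension at most $R_{l-1}$ to be 2-isomorphic to a Euclidean space. This is possible by compactness and the Jordan--von Neumann theorem. Then take $R=R_l\ge l$ so large that
\begin{equation}\label{eq:R}
\tfrac1{10}\sqrt{R/\log R}\ge4+\sqrt{8R_{l-1}}\,\big(lR^{(1-\theta_l)/2}+1\big).
\end{equation}
Let $X$ be the $\ell_2$-sum of all the spaces in all these families. By (\ref{eq:cl}) they have a common modulus of convexity, so $X$ is uniformly convex \cite{day}.

Fix $D$ and $l\ge D$, and write $R=R_l$. Let $P_i$ be the projection of $X$ onto the member $E_{a^i}$ of the $l$-th family. In a member of any other family, every subspace of dimension at most $R$ is $\sqrt{2R_{l-1}}$-isomorphic to a Euclidean space. This follows from John's theorem for the earlier families, and from the choice of $\theta$ for the later ones. Summing over all summands other than $E_{a^i}$, we get, for every linear $T:\R^R\to X$,
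\begin{equation}\label{eq:others}
\E\|(I-P_i)T\e\|^2\le8R_{l-1}\max_t\|Ta^i_t\|^2 .
\end{equation}

Let $Q_i\subset E_{a^i}$ consist of the integer points of $[-2R^{10},2R^{10}]^R$. The union of the $Q_i$ has at most $k=N(4R^{10}+1)^R$ points. Let $f$ map this union into a subspace $Y\subset X$, with
\[
\|x-y\|\le\|f(x)-f(y)\|\le D\|x-y\| .
\]
We show that $\dim Y\ge N/R^4$. Since $\log(N/R^4)/\log k\to1$ as $l\to\infty$, this will prove the theorem.

Fix $i$ and work in $Q_i$. Let $\xi$ be uniform on $\{1,\dots,R^4\}^R$ and put $F(x)=\E f(x+\xi)$. Define a linear map $T_x:\R^R\to Y$ by $T_xe_j=F(x+e_j)-F(x)$. Then $\|T_xe_j\|\le D\le R$. A unit step in $x$ changes the law of $x+\xi$ by $2R^{-4}$ in $\ell_1$ norm, so it changes $T_xe_j$ by at most $2R^{-3}$. Going from $x$ to $x+\e$ one coordinate at a time, we get
\begin{equation}\label{eq:lin}
\|F(x+\e)-F(x)-T_x\e\|\le1\qquad\text{for all }\e\in\{-1,1\}^R .
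\end{equation}
In particular, $\|T_xa^i_t\|\le D\|a^i_t\|+1$.

Also $\|F(x)-f(x)\|\le R^6$. So, with $h=2R^6$,
\[
h(\|\e\|-1)\le\|F(x+h\e)-F(x)\|\le\sum_{u=0}^{h-1}\|F(x+(u+1)\e)-F(x+u\e)\| .
\]
Let $x$ be uniform on $\{1,\dots,R^{10}\}^R$. Each term on the right is at most $R^2$, and the law of $x+u\e$ is within $2R^{-3}$ of the law of $x$ in total variation. Hence $\E_x\|F(x+\e)-F(x)\|\ge\|\e\|-2$. By (\ref{eq:lin}), some $T=T_x$ satisfies $\E\|T\e\|\ge\E\|\e\|-3$.

Now (\ref{eq:Ea}), (\ref{eq:R}) and (\ref{eq:others}) give $\E\|P_iT\e\|\ge1$. So there is a vector $y_i=T\e\in Y$ with $\|y_i\|\le R^2$ and $\|P_iy_i\|\ge1$. Choose norm one functionals $y_i^*$ on $E_{a^i}$ with $y_i^*(P_iy_i)\ge1$. The $N\times N$ matrix $b_{ij}=y_j^*(P_jy_i)$ has rank at most $\dim Y$ and trace at least $N$, and each of its rows has Euclidean norm at most $R^2$. Thus
\[
N^2\le({\rm trace}\,b)^2\le({\rm rank}\,b)\sum_{i,j}b_{ij}^2\le NR^4\dim Y,
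\]
as required.
\endpf

\begin{thebibliography}{NPS}

\bibitem[A+]{al} S. Arora, L. Lov\'asz, I. Newman, Y. Rabani, Y. Rabinovich and S. Vempala, Local versus global properties of metric spaces, SIAM J. Comput. 41 (2012).

\bibitem[Bol]{bol} B. Bollob\'as, The isoperimetric number of random regular graphs, European J. Combin. 9 (1988).

\bibitem[Bo1]{bo1} J. Bourgain, On Lipschitz embedding of finite metric spaces in Hilbert space, Israel J. Math. 52 (1985).

\bibitem[Bo2]{bo2} J. Bourgain, Remarks on the extension of Lipschitz maps defined on discrete sets and uniform homeomorphisms, Lecture Notes in Math. 1267, Springer, 1987.

\bibitem[BC]{bc} B. Brinkman and M. Charikar, On the impossibility of dimension reduction in $\ell_1$, J. ACM 52 (2005).

\bibitem[CMM]{cmm} M. Charikar, K. Makarychev and Y. Makarychev, Local global tradeoffs in metric embeddings, SIAM J. Comput. 39 (2010).

\bibitem[Da]{day} M. M. Day, Some more uniformly convex spaces, Bull. Amer. Math. Soc. 47 (1941).

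\bibitem[Dv]{dv} A. Dvoretzky, Some results on convex bodies and Banach spaces, Proc. Internat. Sympos. Linear Spaces, Jerusalem, 1961.

\bibitem[G]{g} E. D. Gluskin, The diameter of the Minkowski compactum is roughly equal to $n$, Funct. Anal. Appl. 15 (1981).

\bibitem[JL]{jl} W. B. Johnson and J. Lindenstrauss, Extensions of Lipschitz mappings into a Hilbert space, Contemp. Math. 26 (1984).

\bibitem[JLS]{jls} W. B. Johnson, J. Lindenstrauss and G. Schechtman, Extensions of Lipschitz maps into Banach spaces, Israel J. Math. 54 (1986).

\bibitem[JS]{js} W. B. Johnson and G. Schechtman, Sums of independent random variables in rearrangement invariant function spaces, Ann. Probab. 17 (1989).

\bibitem[LLR]{llr} N. Linial, E. London and Y. Rabinovich, The geometry of graphs and some of its algorithmic applications, Combinatorica 15 (1995).

\bibitem[M]{m} J. Matou\v{s}ek, On the distortion required for embedding finite metric spaces into normed spaces, Israel J. Math. 93 (1996).

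\bibitem[N]{n} A. Naor, Metric dimension reduction: a snapshot of the Ribe program, Proc. ICM 2018; arXiv:1809.02376.

\bibitem[NPS]{nps} A. Naor, G. Pisier and G. Schechtman, Impossibility of dimension reduction in the nuclear norm, Discrete Comput. Geom. 63 (2020).

\bibitem[NR]{nr} I. Newman and Y. Rabinovich, Finite volume spaces and sparsification, preprint, 2010.

\bibitem[O]{oa} OpenAI, Subpolynomial dimension reduction in $L_p$, preprint, September 2026, github.com/openai/math.

\bibitem[Sc1]{sc1} G. Schechtman, More on embedding subspaces of $L_p$ in $\ell_r^n$, Compositio Math. 61 (1987).

\bibitem[Sc2]{sc2} G. Schechtman, Dimension reduction in $L_p$, $0<p<2$, arXiv preprint, October 2011.

\end{thebibliography}
\end{document}
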